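\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\mathfrak e}
\newcommand{\h}{\mathsf h}
\newcommand{\Ex}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bsl}{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ad}{Ad}
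\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj*}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[The Ginzburg--Rallis period on $\mathrm E_7$]{The Ginzburg--Rallis period on $\mathrm E_7$ and the central value of the standard $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a tempered, globally generic cuspidal representation of the split adjoint group $\mathrm E_7$ over a number field. We show that if its $L$-function of degree $56$ is nonzero at the center, then $\pi$ transfers to a cuspidal representation of a quaternionic inner form with nonzero Ginzburg--Rallis period. This is one implication of a conjecture of Wan and Zhang. The proof extends Shimizu's form of the Jacquet--Langlands correspondence to $\mathrm E_7$ by means of a new fundamental lemma.
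\end{abstract}
\maketitle

\section*{Introduction}

Fix a number field $F$ with adele ring $\A$, and write $[X]=X(F)\bsl X(\A)$ for a group $X$ over $F$. The split adjoint group $\mathrm E_7$ has a parabolic subgroup with Levi factor of type $A_1^3$ whose unipotent radical $U$ carries a generic character $\psi_U$ with stabilizer $\PGL_2$. Twisting by a quaternion algebra $D$ gives an inner form $\mathrm E_{7,D}$ containing $PD^\times\ltimes U_D$. For a cusp form $\varphi$ on $\mathrm E_{7,D}$, put
\[
\cP_D(\varphi)=\int_{[PD^\times]}\int_{[U_D]}\varphi(uh)\psi_U(u)\,du\,dh .
\]
This is the last member of a series that contains the trilinear period on $\GL_2^3$ and the period of Ginzburg and Rallis on $\GL_6$ \cite{GR}. The $L$-function attached to it is the standard $L$-function $L(s,\pi)$ of degree $56$. In \cite[\S1.3]{WZ} one finds the following prediction.

\begin{conj*}[Wan--Zhang]
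Let $\pi$ belong to a tempered cuspidal $L$-packet of $\mathrm E_7$. Then these two conditions are equivalent.
\begin{enumerate}
\item $L(\frac12,\pi)\ne0$.
\item For some quaternion algebra $D$, possibly split, $\cP_D$ is nonzero on a member of the packet on $\mathrm E_{7,D}$.
\end{enumerate}
\end{conj*}

We prove that (1) implies (2). The packets of $\mathrm E_7$ are conjectural, so we use near equivalence in their place. By $L(\frac12,\pi)\neq0$ we mean that the meromorphic function $L^S(s,\pi)$ has no zero at $\frac12$ for all sufficiently large finite sets $S$ of places. For tempered $\pi$ this is the usual condition.

\begin{thm}\label{main}
Let $\pi$ be a globally generic cuspidal automorphic representation of the split adjoint group $\mathrm E_7$ over $F$. Assume that $\pi_v$ is tempered for infinitely many $v$. If $L(\frac12,\pi)\ne0$, then there are a quaternion algebra $D$ over $F$ and a cuspidal automorphic representation $\pi_D$ of $\mathrm E_{7,D}(\A)$ such that $\pi_{D,v}\simeq\pi_v$ for almost all $v$ and $\cP_D$ is nonzero on $\pi_D$.
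\end{thm}

There is no condition on $F$ or on the ramification of $\pi$. The existence of the transfer $\pi_D$ is part of the conclusion. We do not prove that (2) implies (1), nor that $D$ is unique.

\subsection{The strategy of the proof}
For $\GL_6$, Pollack, Wan and Zydor \cite{PWZ} pass from the split period to the $L$-value by means of a residual Eisenstein series on $\mathrm E_6$. In the opposite direction the model is the proof of Jacquet's conjecture by Harris and Kudla \cite{HK}. It has three steps. The $L$-function is represented by an integral against a Siegel Eisenstein series on $\GSp_6$. The Siegel--Weil formula turns the central value into a sum of theta integrals indexed by quaternion algebras. Finally, Shimizu's theorem \cite{Sh} identifies the theta lifts with automorphic forms on the inner forms.

Ginzburg and Rallis \cite{GR} carried out the first two steps for $\GL_6$, and Ginzburg \cite{Gi} found an integral representation for $\mathrm E_7$. The obstacle is the third step. Cauchi and Gutierrez Terradillos \cite{CG}, who treat everywhere unramified forms on $\GL_4\times\GL_2$, point out the need for it there. As far as we know, the implication $(1)\Rightarrow(2)$ for $\mathrm E_7$ has not been treated in the literature. The comparison in \cite{MWZ} concerns the dual period.

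Our substitute for Shimizu's theorem is an identity between two relative trace formulas (Proposition \ref{geom}). One is the Kuznetsov formula of $\mathrm E_{7,D}$ with respect to $U_D$, with orbital integrals $O_f$. The other pairs the Whittaker period on the split group with a theta period for $\Sp_6\times\mathrm O(D)$, and has orbital integrals $\Theta_{f,\Phi}$. Both are functions on the Levi subgroup $M_D$; see \S\ref{ss:orb}. The main new ingredient is the following fundamental lemma, in which $G$ is the similitude group of $\mathrm E_7$.

\begin{thm}\label{FL}
There is $p_0$ with the following property. Over a non-archimedean local field of residue characteristic $p>p_0$, let $\psi$ be unramified, let $D=M_2$, and let $\Phi_0$ be the characteristic function of $M_2(\cO)^3$. Then $O_T=\Theta_{T,\Phi_0}$ for every $T$ in the spherical Hecke algebra of $G$.
\end{thm}

We check the identity by hand only for the simplest orbits. A positivity argument shows that the other orbits carry little $L^2$-mass. Over function fields both sides come from complexes that commute with Verdier duality, and a weight argument then turns the approximate identity into an exact one. The use of perverse sheaves for Kloosterman integrals goes back to Ng\^o \cite{Ngo}. The shape of the comparison was suggested by the varieties of Moore and Tachikawa \cite{MT}. Related comparisons are that of Jacquet and Rallis for $\Sp_{2n}\bsl\GL_{2n}$ \cite{JR}, and that of Mao and Wan for orthogonal groups \cite{MaW}, which also involves theta functions.

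We have no smooth transfer, so at the bad places we use only test functions supported on the open orbit. We show that such functions still detect $\pi$.

\subsection{Structure of the paper}
Section \ref{s:groups} defines the groups and the orbital integrals. Section \ref{s:eis} treats the Rankin--Selberg integral and the growth of Fourier coefficients. Section \ref{s:test} constructs the test functions. In section \ref{s:proof} we deduce Theorem \ref{main} from Theorem \ref{FL}, which is proved in section \ref{s:FL}.

\section{Preliminaries on $\mathrm E_7$ and its subgroups}\label{s:groups}

\subsection{The groups}
Let $G$ be the Levi subgroup of type $\mathrm E_7$ of the split group $\mathrm E_8$. Its center is $Z\simeq\Gm$, its derived group is simply connected, and $G/Z$ is the adjoint group. Automorphic functions will always be $Z(\A)$-invariant, and $g\varphi$ denotes a right translate. Let $\nu$ generate $X^*(G)$. Fix a pinned Borel subgroup $B=T_0N$, number the simple roots $\alpha_i$ as in Bourbaki, and extend the fundamental weights $\varpi_i$ to $T_0$. We identify $\g$ with its dual by an invariant form. A bar denotes an opposite subgroup.

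Let $Q=LV$ be the standard parabolic subgroup whose Levi factor has the simple roots $\alpha_2,\alpha_4,\alpha_5,\alpha_6,\alpha_7$. Taking them in this order gives a representation $\varrho:L\to\GL_6$, which we normalize by $\varrho(z)=z$ on $Z$. Let $P=MU$ correspond to $\alpha_2,\alpha_5,\alpha_7$, and put $I=\{1,3,4,6\}$ and $A=M/M^{\rm der}$. Writing $\varrho(m)=\diag(x_1,x_2,x_3)$, we have
\[
M=\{(x,a)\in\GL_2^3\times A:\ \det x_j=d_j(a)\}
\]
for certain characters $d_j$ of $A$. Let $s(a)\in M$ be the element with $x_j=\diag(1,d_j(a))$. Let $\Sp_6\subset L^{\rm der}=\SL_6$ be the group of the form $J=e_1\wedge e_2+e_3\wedge e_4+e_5\wedge e_6$. It contains $M^{\rm der}=\SL_2^3$.

For $R=N,U,\bar U,\bar V$ we define a homomorphism $\chi_R:R\to\mathbb G_a$.
\begin{itemize}
\item $\chi_N$ is the sum of the simple root coordinates.
\item $\chi_U(u)=u_{\alpha_1}+u_{\alpha_3}+\tr u_{12}+\tr u_{23}$, where $u_{ij}$ are the $2\times2$ blocks of the image of $u$ in $\GL_6$. The definition of $\chi_{\bar U}$ is the same, with negative roots.
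\item The abelianization of $\bar V$ is the sum of the root group of $-\alpha_1$ and an exterior square. We let $\chi_{\bar V}$ be the $\Sp_6$-invariant homomorphism that agrees with $\chi_{\bar U}$ on the root groups of $-\alpha_1$ and $-\alpha_3$.
\end{itemize}
In each case there is an even $\mathfrak{sl}_2$-triple, with neutral element $\h$ and lowering element $\xi$, such that $\Lie R$ is the sum of the positive $\h$-weight spaces and $\chi_R=\langle\xi,\cdot\rangle$. The Bala--Carter types are $\mathrm E_7,\mathrm E_6,\mathrm E_6,\mathrm D_4$. The stabilizers of $\chi_R$ in the Levi factors are $Z$, $H_0$, $H_0$ and $C$. Here $\varrho$ identifies $C$ with $\GSp_6$, and $H_0\subset C$ with the diagonal $\GL_2$. For $R=\bar V$ the triple is principal in the first summand of
\begin{equation}\label{dec}
\g^{\rm der}=\g_2\oplus\mathfrak{sp}_6\oplus(\mathbf 7\otimes\mathbf{14}).
\end{equation}
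The weights of $\mathbf{14}$ are the short roots $\pm\ep_i\pm\ep_j$ of $\Sp_6$ and, twice, $0$.

Fix a nontrivial character $\psi$ of $F\bsl\A$. Put $\psi_R=\psi\circ\chi_R$ and $\varphi^R(g)=\int_{[R]}\varphi(rg)\psi_R(r)\,dr$. Put $H=\Sp_6\ltimes\bar V$, and extend $\psi_{\bar V}$ to a character $\psi_H$ trivial on $\Sp_6$. If $\varphi$ is rapidly decreasing, then so is $\varphi^R$ on the stabilizer of $\chi_R$, because the homogeneous spaces in question are quasi-affine \cite[Appendix A]{BP}.

Twisting by the class of $D$ in $H^1(F,H_0/Z)$ gives $G_D$, with $G_D/Z=\mathrm E_{7,D}$. The subgroups $U,\bar U$ and their characters are twisted along with it. The group $H_0$ becomes $D^\times$, and
\[
M_D=\{(x,a)\in(D^\times)^3\times A:\ \Nm x_j=d_j(a)\}.
\]

\subsection{The open orbits}\label{ss:open}
Let $H_1$ be $\bar U$ or $H$. For $i\in I$ there is a regular function $\Delta_i$ on $G$ with $\Delta_i(hmu)=\varpi_i(m)$ on $H_1MU$. For $\bar U$ it is a generalized minor. For $H$, note that the $\bar V$-invariants in the dual of the $i$-th fundamental representation form a character of $L$ if $i=1,3$, and a second or fourth exterior power if $i=4,6$. So they contain an $\Sp_6$-fixed vector. The condition $\Delta_1\Delta_3\neq0$ defines $\bar VLV$, and there $\Delta_4,\Delta_6$ are, up to units, the corner Pfaffians of ${}^t\varrho(l)J\varrho(l)$.

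Thus in both cases $H_1P=\{\prod_{i\in I}\Delta_i\ne0\}$. The $\Delta_i$ are irreducible, since their weights are fundamental. We have $H\cap P=M^{\rm der}$, and $(h,a,u)\mapsto h\,s(a)u$ is an isomorphism $H\times A\times U\to HP$.

\subsection{The orbital integrals}\label{ss:orb}
Let $\omega$ be the Weil representation of $\Sp_6\times\mathrm O(D)$ on $\cS(D^3)$, in the model where $(b_1,b_2,b_3)\in N\cap M$ acts by $\psi(\sum b_j\Nm x_j)$. We inflate it to $H$. For $D=M_2$ there is also the \emph{linear model}, in which $\Sp_6$ acts on $\cS(M_{2\times6})$ by right translation. One passes from it to $\omega$ by a Fourier transform in the second column of each $2\times2$ block, from $(v_j,y_j)$ to $x_j=(v_j,z_j)$, with kernel $\psi(\det(z_j,y_j))$.

Work over a local field or over $\A$. For a test function $f$ on $G_D$, a test function $f'$ on $G$, $\Phi\in\cS(D^3)$ and $m=(x,a)\in M_D$, define
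\begin{align*}
O_f(m)&=\delta_P(a)^{1/2}\int_{\bar U_D}\int_{U_D}f(\bar umu)\,\psi_{\bar U}(\bar u)^{-1}\psi_U(u)^{-1}\,du\,d\bar u,\\
\Theta_{f',\Phi}(m)&=\delta_P(a)^{1/2}|d_1d_2d_3(a)|\int_H\int_Uf'(h\,s(a)u)\,(\omega(h^{-1})\Phi)(x)\,\psi_H(h)^{-1}\psi_N(u)^{-1}\,du\,dh .
\end{align*}
In the unramified situation all groups of integral points have volume one.

\section{Eisenstein series and Fourier coefficients}\label{s:eis}

Let $\cT$ be the space of smooth functions on $[G/Z]$ all of whose derivatives are $O(\|g\|^{n_0})$. Here $n_0$ is fixed, and so large that the smooth vectors of $L^2([G/Z])$ embed in $\cT$. Continuity always refers to the Fr\'echet subspaces of fixed level.

\subsection{Root exchange}
We use root exchange \cite[\S7.1]{GRS} along a line of gradings, as in \cite{GGS}. Let $\h_\tau=\h_0+\tau\la$ be a line of real cocharacters of $T_0$. Let $\xi_0+\xi_1\in\g(F)$ commute with $\la$, where $\xi_0$ has weight $-2$ and $\xi_1$ has weights in $(-2,-1)$. Let $R_\tau$ be the group whose Lie algebra is the sum of the $\h_\tau$-weight spaces of weight $>1$. Then $\xi_0+\xi_1$ defines a character of $[R_\tau]$. Write $\ell_\tau$ for the corresponding Fourier coefficient at the identity.

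Call $\tau$ \emph{critical} if the space $W$ of weight $1$ is nonzero. In all cases below $W=W^+\oplus W^-$ according to the sign of the $\la$-weight, and the \emph{radical} $W^0=W\cap\g^{\xi_0}$ of the form $\langle\xi_0,[\cdot,\cdot]\rangle$ lies in $W^+$. Just before and just after $\tau$ the group is $R_{\tau\mp}=R_\tau\exp W^\mp$. Put
\[
\Ex\ell(\varphi)=\int_{W^-(\A)}\ell(e^x\varphi)\,dx .
\]
This takes functionals equivariant under $R_{\tau+}$ to functionals equivariant under $R_{\tau-}$. The root exchange lemma says that the Fourier expansion of $\ell_{\tau-}$ along $W^0$ is
\begin{equation}\label{ex1}
\ell_{\tau-}=\sum_{a\in(W^0)^*(F)}\Ex\ell_{\tau+,a},
\end{equation}
where $\ell_{\tau+,a}$ is formed with the character modified by $a$. Moreover, for each $\varphi$ there is $\varphi'$ such that
\begin{equation}\label{ex2}
\Ex\ell(g\varphi)=|\det(g|W^-)|\,\ell(g\varphi')
\end{equation}
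for all continuous $\ell$ with the equivariance of $\ell_{\tau+}$, and all $g$ that commute with $\h_0$ and $\la$ and preserve the form on $W$. Every $\varphi'$ arises in this way. Indeed, if $\varphi=\int\phi(w)e^w\varphi''\,dw$, with $\phi$ a Schwartz function on a complement of $W^0$ in $W^+$, one takes $\varphi'=\int_{W^-}\hat\phi(x)e^x\varphi''\,dx$. The Dixmier--Malliavin theorem, applied to one coordinate at a time, gives both assertions. The same holds locally. For a spherical vector at a place of large residue characteristic one can take $\varphi'=\varphi$.

\subsection{The Rankin--Selberg integral}
Let $\cF_s$ be a section of the representation of $(C/Z)(\A)$ obtained by normalized induction from the character $|\ep_1+\ep_2+\ep_3|^{2s}$ of the Siegel parabolic subgroup $Q_C$. Let $E(g,\cF_s)$ be its Eisenstein series, which is holomorphic at $s=0$. For a cusp form $\varphi$ put
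\[
\cZ(\varphi,\cF_s)=\int_{[C/Z]}\varphi^{\bar V}(g)E(g,\cF_s)\,dg .
\]
We claim no novelty for this integral (see \cite{Gi,GR}), but we prove the exact statement that we need.

\begin{prop}\label{RS}
If $\varphi^N=0$, then $\cZ(\varphi,\cF_s)=0$. If $\pi$ is globally generic and $L(\frac12,\pi)\ne0$, then $\cZ(\varphi,\cF_0)\ne0$ for some $\varphi\in\pi$ and some section.
\end{prop}

\begin{proof}
\emph{Unfolding.} Let $\h,\xi$ belong to $\bar V$. For a short root $\beta$ of $\Sp_6$, let $\e_\beta\subset\mathbf7\otimes\mathbf{14}$ be the line of weight $\beta$ and $\h$-weight $-6$. By \eqref{dec}, the nonzero weight spaces of $\g^\xi$ under the torus of $\Sp_6$ are spanned by the $\e_\beta$ and the root spaces of $\mathfrak{sp}_6$. We follow three segments. On each of them the radical is zero except at the first and last critical values.
\[
\begin{array}{llll}
\h_\tau&&\text{first radical}&\text{last radical}\\ \hline
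\h+(\tau,\tau,\tau)&0\le\tau\le\frac{15}4&\text{roots }\ep_i+\ep_j\ (i\le j)&\e_{\ep_i+\ep_j}\ (i<j)\\[2pt]
\h+(\tau,\frac{15}4,\frac{15}4)&\frac{15}4\le\tau\le\frac{45}4&\text{roots }\ep_1-\ep_j&\e_{\ep_1-\ep_j}\\[2pt]
\h+(12+\tau,4+\tau,4-\tau)&0\le\tau\le5&\text{root }\ep_2-\ep_3&\text{root }{-2\ep_3}
\end{array}
\]
The group $R_\tau$ at the end of a segment is the group at the beginning of the next. Let $a_1,a_2,a_3$ be weight vectors dual to $\e_{\ep_2+\ep_3}$, to $\e_{\ep_1-\ep_2}$ and to the root space of $-2\ep_3$. On the three segments $(\xi_0,\xi_1)$ is $(\xi,0)$, $(\xi,a_1)$ and $(\xi+a_1+a_2,0)$. The form on $W$ is always the one given by $\xi$, with one exception. At $\tau=\frac72$ on the third segment, $a_1$ pairs $W^+=\e_{\ep_2-\ep_3}$ with the root space $W^-$ of $2\ep_3$.

Let $N_1,N_2,N_3$ be the subgroups given by the first radicals. Their product is the maximal unipotent subgroup $N_C$ of $C$. Write $Q_C/Z=M_1N_1$. Then $M_i$ acts transitively on the nonzero linear forms on the last radical of the $i$-th segment, and the stabilizer of $a_i$ is $M_{i+1}N_{i+1}$. Here $M_2\simeq\GL_2$, $M_3\simeq\Gm$ and $M_4=N_4=1$.

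Now unfold the Eisenstein series and apply \eqref{ex1}. On the $i$-th segment, the integral over $[N_i]$ selects $a=0$ at the first critical value. At the last critical value the term $a=0$ vanishes by cuspidality, and the other terms unfold against $M_i(F)$. At the end we reach $\h+(17,9,-1)$. By \eqref{dec} this element is even and regular, and has seven roots of weight $2$. Four of them form the system $\mathrm D_4$ in which $\xi$ is principal. The others restrict to $\ep_1-\ep_2$, $\ep_2+\ep_3$, $-2\ep_3$, and are the nodes $1,6,7$ of the diagram. So the final coefficient $\mathsf W$ is a Whittaker coefficient, and
\[
\cZ(\varphi,\cF_s)=\int_{(ZN_C)(\A)\bsl C(\A)}(\Ex^{(1)}\Ex^{(2)}\Ex^{(3)}\mathsf W)(g\varphi)\,\cF_s(g)\,dg,
\]
where $\Ex^{(i)}$ is the product of the exchanges on the $i$-th segment.

Use the Iwasawa decomposition $g=tk$. By \eqref{ex2}, all exchanges but the exceptional one contribute only a modulus character. What remains is $\int\mathsf W(t\,x_{2\ep_3}(r)\varphi_k)\,dr$, with $\varphi_k$ in a bounded set. Since
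\[
2(\ep_1+\ep_2+\ep_3)=2(\ep_1-\ep_2)+4(\ep_2+\ep_3)+(-2\ep_3),
\]
the usual gauge estimates give absolute convergence for $\operatorname{Re}s\gg0$. This justifies the unfolding and proves the first assertion.

\emph{The unramified factor.} Let $X=q^{-s-1/2}$. For $t$ of valuation $\mu=n_1\varpi^\vee_1+n_6\varpi^\vee_6+n_7\varpi^\vee_7$, put $\deg\mu=2n_1+4n_6+n_7$. The following characters of $t$ occur:
\begin{itemize}
\item $5\ep_1+3\ep_2-\ep_3$, from the Casselman--Shalika formula and the ordinary exchanges;
\item $2\ep_3$, from the exceptional exchange;
\item $-6\ep_1-4\ep_2-2\ep_3$, from the measure;
\item $(2s+2)(\ep_1+\ep_2+\ep_3)$, from the section.
\end{itemize}
Together they give $X^{\deg\mu}$. The shell $|r|=q^j$, $j\ge1$, replaces $\mu$ in the Whittaker function by $\mu'=\mu+j\alpha_7^\vee$, and $\deg\mu=\deg\mu'+2j$. It carries the factor $1-q^{-1}$ if $j\le n'_7$, the factor $-q^{-1}$ if $j=n_7'+1$, and $0$ otherwise. So the local integral is
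\[
(1-q^{-1}X^2)\sum_{n_1,n_6,n_7\ge0}\operatorname{ch}_\mu(\pi_v)\,X^{\deg\mu}(1+X^2+\dots+X^{2n_7}),
\]
where $\operatorname{ch}_\mu$ is the irreducible character of the dual group. By \cite{Br}, the algebra of highest weight vectors in $\operatorname{Sym}(\mathbf{56})$ is a polynomial algebra. Its generators have degrees $1,2,3,4,4$ and weights $\varpi^\vee_7,\varpi^\vee_1,\varpi^\vee_7,\varpi^\vee_6,0$. Hence, for $S$ large,
\[
\cZ(\varphi,\cF_s)=\cZ_S(\varphi,\cF_s)\,\frac{L^S(s+\frac12,\pi)}{\zeta^S(2s+2)\zeta^S(4s+2)} .
\]

\emph{The factor at $S$.} Over $F_S$, put $\cZ_4=\mathsf W$ and
\[
\cZ_i(\varphi)=\int_{M_{i+1}N_{i+1}\bsl M_i}\Ex^{(i)}\cZ_{i+1}(m\varphi)\,c_{i,s}(m)\,dm .
\]
Here the characters $c_{i,s}$ are those for which $\cZ_S=\int_{Q_C\bsl C}\cZ_1(g\varphi)\cF_s(g)\,dg$. By \eqref{ex2} we may omit $\Ex^{(i)}$, at the cost of changing $c_{i,s}$ and replacing $\varphi$ by a vector $\varphi'$ that we are free to choose. The map $m\mapsto m^{-1}a_i$ identifies the domain with $(W^0)^*\smallsetminus0$, where $W^0$ is the last radical. Let $\sigma$ be a local section of this map and $\beta$ a bump function. Take $\varphi'=\int_{W^0}e^w\phi(w)\,dw$, where the Fourier transform of the vector-valued function $\phi$ is $a\mapsto\beta(a)\sigma(a)^{-1}\varphi''$. Then $\cZ_i(\varphi)$ is $\cZ_{i+1}(\varphi'')$ times an entire function of $s$ that is nonzero at $0$.

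The outer integral is treated in the same way, by a smooth section with values in $\pi$ and small support in $Q_C\bsl C$. For these data $\cZ_S$ is entire and nonzero at $0$. The Eisenstein series is continuous on smooth sections \cite{La}, so $\cZ(\varphi,\cF_0)\neq0$ for some pure tensor, which we may take to be $K$-finite.
\end{proof}

\subsection{The Siegel--Weil formula}\label{ss:SW}
For $\Phi\in\cS(D(\A)^3)$, let $E_\Phi$ be the Eisenstein series at $s=0$ of the section whose restriction to $\Sp_6(\A)$ is $g\mapsto\omega(g)\Phi(0)$. For $h=(h_1,h_2)\in D^\times(\A)^2$ put
\[
c=\Nm(h_1h_2^{-1}),\qquad t_h=\diag(1,c)\in H_0(\A),\qquad \Phi_h(x)=|c|^{-3}\Phi(h_1^{-1}xh_2).
\]
For $g\in\Sp_6(\A)$ put $\theta(g,h;\Phi)=\sum_{x\in D^3}\omega(g)\Phi_h(x)$. We use two facts, due to Kudla and Rallis \cite{KR}; for arbitrary $F$ see \cite[\S4]{HK} and \cite{Ic}.
\begin{enumerate}
\item The functions $E(\cdot,\cF_0)$ are spanned by translates of the $E_\Phi$, as $D$ and $\Phi$ vary.
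\item Let $v$ be a finite place of large residue characteristic where the data are unramified. Then $E_\Phi(gt_h)$ is a nonzero constant times $\int_{[\SO(D)]}\theta(g,h'h;\alpha\Phi)\,dh'$. Here $\alpha=1$ if $D$ is a division algebra. If $D$ is split, $\alpha$ is a spherical Hecke operator for $\SO(D_v)$ with nonzero eigenvalue $\alpha(1)$ on the constants. The integral converges absolutely, locally uniformly in $g$ and $h$.
\end{enumerate}
To have $\SO(D)$ in place of $\mathrm O(D)$ in (2), we take $\Phi$ invariant under the main involution of $D_w$ at every place $w$. Averaging achieves this and does not change $E_\Phi$.

\subsection{Growth of Fourier coefficients}
The periods above are not continuous on the smooth vectors of $L^2$. A Hecke operator at one place repairs this. We write $\cH$ for spherical Hecke algebras and $K_v=G(\cO_v)$.

\begin{prop}\label{growth}
Let $(R,C',\vartheta)$ be $(\bar V,C,E_\Phi)$, $(U,H_0,1)$ or $(\bar U,H_0,1)$, and let $\vartheta$ be unramified at $v$. There is $y\in\cH(G_v)\otimes\cH(C'^{\,\rm der}_v)$ with the following properties.
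\begin{enumerate}
\item For $\varphi\in\cT^{K_v}$, the function $(y\varphi)^R$ is rapidly decreasing on $[C'/Z]$, continuously in $\varphi$.
\item Let $z\in\cH(G_v)$ be obtained by evaluating the second factor of $y$ at the Satake parameter of $\vartheta$. Then $z$ is nonzero at every tempered parameter.
\end{enumerate}
Consequently $\varphi\mapsto\int_{[C'/Z]}(y\varphi)^R\vartheta$ is continuous on $\cT^{K_v}$. It equals $\int_{[C'/Z]}(z\varphi)^R\vartheta$ if $\varphi$ is rapidly decreasing.
\end{prop}

\begin{proof}
Let $\la_i$ run over $(1,0,0),(1,1,0),(1,1,1)$ if $C'=C$, and be the positive coroot if $C'=H_0$. Let $L'$ be the centralizer of $\h$, and put $\kappa_i=\langle\rho_{L'}-\rho_{C'},\la_i\rangle$, with positive systems for which the $\la_i$ are dominant. These numbers are $2,3,3$ in the first case and $2$ in the second. In terms of Satake transforms, put
\[
y=\prod_iy_i,\qquad y_i=\prod_{\mu\in W_G\la_i}\ \prod_{\mu'\in W_{C'}\la_i}(e^\mu-q^{\kappa_i}e^{\mu'}).
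\]
The Satake parameter of $E_\Phi$ is $(q,q,1)$. So in all cases $e^{\mu'}$ takes at $\vartheta$ a value $q^j$ with $|j|<\kappa_i$. This gives (2).

For (1), fix a real dominant cocharacter $\la\ne0$ of $C'^{\,\rm der}$ and put $a_t=\exp(t\la)\in C'(F_\infty)$. Write $\ell\sim\ell'$ if, for every $\varphi\in\cT$ and every $n$, we have $(\ell-\ell')(a_t\varphi)=O(e^{-nt})$ as $t\to\infty$. Follow the line $\h+\tau\la$, starting from $\ell_0(\varphi)=\varphi^R(1)$. We have $W^0\subset W^+$ because $\h$ has no positive weight on $\g^\xi$. Since $\Ad(a_t^{-1})$ contracts $W^0$, integration by parts in \eqref{ex1} gives $\ell_{\tau-}\sim\Ex\ell_{\tau+}$. By \eqref{ex2}, $\Ex$ respects $\sim$. Hence
\[
\ell_0\sim\ell':=\Ex\cdots\Ex\,\ell_\infty .
\]
Here $\ell_\infty$ is a Fourier coefficient, on the Levi factor, of the constant term along the parabolic subgroup $P_\la\subset G$.

Let $\la_i$ occur in $\la$ with nonzero coefficient, and let $b$ be its value at a uniformizer of $F_v$. The nonzero weights of $C'$ on $\g$ are roots of $C'$, so $b$ is central in the Levi factor of $P_\la$. Write $\prod_{\mu\in W_G\la_i}(X-e^\mu)=\sum_kz_kX^k$. The Satake isomorphism gives
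\[
\sum_k\delta_{P_\la}(b)^{-k/2}(z_k\varphi)_{P_\la}(b^kg)=0\qquad(g\in G(\A),\ \varphi\in\cT^{K_v}).
\]
Moving $b^k$ through the exchanges produces its modulus on $R\cap\bar P_\la$. This cancels the contribution of $R$ and $\bar R$ to $\delta_{P_\la}^{1/2}$. Thus
\[
\sum_kq^{k\langle\rho_{L'},\la_i\rangle}\,\ell'(b^kc\,z_k\varphi)=0\qquad(c\in C'(F_v)).
\]
Consider $\ell_0(a_tc\varphi)$ as a function of $(c,\varphi)$, with values in functions of $t$ modulo those that are $O(e^{-nt})$ for all $n$. It is left invariant in $c$ under the unipotent radical of $P_\la\cap C'$, because $\varphi^R$ is approximated by its constant term on $C'$. Let $\beta$ be left translation of $c$ by $b$, normalized by the modulus of $P_\la\cap C'$. Our function is killed by $\prod_{\mu'}(\beta-e^{\mu'})$. By the last display it is also killed by $\prod_\mu(q^{\kappa_i}\beta-e^\mu)$. So it is killed by their resultant, which is $y_i$.

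Therefore $(y\varphi)^R(a_tc)=O(e^{-nt})$ for all $n$. By the Banach--Steinhaus theorem the constant is bounded by a seminorm of $\varphi$, uniformly for $c$ in a compact subset of $C'(\A)$. As $\cT$ has moderate growth, the bound $O(e^{-(n-1)t})$ then holds for all directions near $\la$. The set of directions is compact, and reduction theory gives (1).
\end{proof}

\section{Test functions supported on the open orbit}\label{s:test}

\subsection{A finiteness lemma}
Let $S$ be a finite set of places containing the archimedean ones.

\begin{lem}\label{finite}
Let $\pi$ be a cuspidal representation of $(G/Z)(\A)$, unramified outside $S$. Only finitely many cuspidal representations $\pi'$, counted with multiplicity, satisfy $\pi'_w\simeq\pi_w$ for all $w\notin S$.
\end{lem}

\begin{proof}
Let $\mathbf P=G\mathbf N\subset\mathrm E_8$, so that $\Lie\mathbf N=\mathbf{56}\oplus\mathbf1$. For an irreducible unitary representation $\sigma$ of $G(F_w)$, let $\mathsf M$ be the standard intertwining operator from the induction of $\sigma|\nu|^s$ from $\mathbf P$ to its induction from $\bar{\mathbf P}$. Let $j(\sigma)=j(s,\sigma)$ be the scalar obtained by composing $\mathsf M$ with the operator in the other direction. We take $s$ imaginary and away from the poles. Then $\|\mathsf Mf\|^2=j(\sigma)\|f\|^2$. Let $\eta$ be a unitary Hecke character, composed with $\nu$. The functional equation of the global intertwining operator gives
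\begin{equation}\label{jprod}
\prod_{w\in S}j(\pi'_w\eta_w)=\prod_{w\in S}j(\pi_w\eta_w).
\end{equation}
The restrictions of $\eta$ to the groups $\cO_w^\times$, $w\in S$, can be prescribed at will.

At an archimedean place, embed $\sigma$ in a principal series. Then $j$ is the product of $57$ factors for $\SL_2$, one for each root in $\mathbf N$. Up to constants such a factor is $z^{-1}\tan(\pi z/2)^{\pm1}$ or $(z^2-m^2/4)^{-1}$, where $z$ or $(z,m)$ is the parameter of the inducing character along the coroot. When $|\operatorname{Im}z|\ge1$ its size is that of $|z|^{-1}$ or $(|z|+|m|)^{-2}$. Taking $|s|$ large, we see that the finite parts of the two sides of \eqref{jprod} are comparable, with constants that depend only on $F$.

\emph{A local estimate.} Let $w$ be finite, with uniformizer $\varpi$. Let $\Lambda$ be a Chevalley lattice of $\mathrm E_8$ with dual $\Lambda^*$, and put $\mathbf K_n=\exp(\varpi^n\Lambda)$. If $Y\in\g$ and $\varpi^{2n}Y$ lies in a small fixed lattice, then $\exp X\mapsto\psi(\langle Y,X\rangle)$ is a character of $\mathbf K_n$. Say that $Y$ \emph{occurs} in $\sigma$ at level $n$ if $\mathbf K_n\cap G$ has an eigenvector with this character. Consider a sequence $(\sigma,n,Y)$ of this kind with $n\to\infty$ and $\varpi^{2n}Y\to Y_\infty$. Suppose that $d(Y_\infty)\ne0$, where $d=\det(\ad(\cdot)|\Lie\mathbf N)$. We claim that eventually
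\begin{equation}\label{jest}
1\ll q^{114n}j(\sigma)\ll|d(Y_\infty)|^{-1},
\end{equation}
uniformly in $s$, with constants that depend only on $w$.

Let $f$ be the $\mathbf K_n$-eigenvector supported on $\mathbf P\mathbf K_n$ whose value at $1$ is a unit eigenvector in $\sigma$. Then $\|f\|^2\asymp q^{-57n}$. For $u\in\mathbf N(\cO)$ the integral defining $\mathsf Mf(u)$ is over $\bar{\mathbf N}\cap\mathbf K_n$. So $\|\mathsf Mf(u)\|\le\vol(\bar{\mathbf N}\cap\mathbf K_n)\asymp q^{-57n}$, with equality for $u\in\mathbf K_n$. This gives the lower bound.

If $\mathsf Mf(k)\ne0$ with $k\in\mathrm E_8(\cO)$, then
\[
\Ad(k)Y\in Y'+\Lie\bar{\mathbf N}+\varpi^{-n}\Lambda^*
\]
for some $Y'$ occurring in $\sigma$. As $\sigma$ is irreducible, the characters of $Y$ and $Y'$ intertwine. So these elements are $G$-conjugate after changes in $\varpi^{-n}\Lambda^*$; this observation is Howe's. Pass to a limit point $(k,Y'_\infty)$. Then $Y'_\infty$ has the same $G$-invariants as $Y_\infty$. Since $d\ne0$, the set $Y'_\infty+\Lie\bar{\mathbf N}$ is one $\bar{\mathbf N}$-orbit, and the semisimple part of $Y_\infty$ has its centralizer in $G$. It follows that $k\in\bar{\mathbf P}$. Hence $\mathsf Mf$ is eventually supported on the cosets $\bar{\mathbf P}u$ with $u\in\mathbf N(\cO)$ and $\Ad(u)Y-Y\in\varpi^{-n}\Lambda^*$. These $u$ have volume $\ll q^{-57n}|d(Y_\infty)|^{-1}$. This proves \eqref{jest}.

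Let $h_0$ be the central element of $\g$ with $d(X+ch_0)=2c\det(c+X|\mathbf{56})$ for $X\in\g^{\rm der}$. Let $c_\eta h_0$ represent $\eta_w$ near the identity. If $\sigma$ has bounded depth and $\eta_w$ is sufficiently ramified, then \eqref{jest} with $q^{2n}\asymp|c_\eta|$ gives
\begin{equation}\label{jstab}
j(\sigma\eta_w)\asymp|c_\eta|^{-57}.
\end{equation}

\emph{The depth is bounded.} Suppose that the depth of $\pi'_w$ tends to infinity along a sequence. By \cite{MP}, $\pi'_w$ contains a minimal $K$-type, represented by a compact coset without nilpotent elements. Up to conjugation and scaling there are finitely many such cosets. So, along a subsequence, there is $X$ occurring in $\pi'_w$ at a level $n\to\infty$ such that $\varpi^{2n}X$ tends to a non-nilpotent $X_\infty\in\g^{\rm der}$. For small $c\ne0$ we have $|d(X_\infty+ch_0)|\gg|c|^{56}$. Choose $\eta$ with $c_\eta=\varpi^{-2n}c$ at $w$. At the other finite places of $S$, let it be so ramified that \eqref{jstab} applies to both $\pi$ and $\pi'$. By \eqref{jest} and \eqref{jstab}, the ratio of the finite parts of \eqref{jprod} is eventually $O(|c|)$. This is impossible for small $c$.

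\emph{Conclusion.} Now fix one $\eta$ for which \eqref{jstab} holds for all $\pi'$ at all finite places of $S$. The archimedean parts of \eqref{jprod} are then comparable for all imaginary $s$. For each $\pi'$ we can choose $s$ in a fixed bounded set so that $|\operatorname{Im}z|\ge1$ in every factor. This bounds the infinitesimal character of $\pi'$, and hence its lowest $K$-types. The Casimir operator has discrete spectrum on cusp forms of given level and $K$-type, and the lemma follows.
\end{proof}

\subsection{Supports of Bessel distributions}
The next lemma is related to the nonvanishing of Bessel functions in \cite[Appendix A]{ILM}.

\begin{lem}\label{support}
Let $\pi_1,\dots,\pi_k$ be irreducible generic representations of $G(F_w)$, with generalized Whittaker vectors $\mathsf w_i$ and continuous functionals $\zeta_i$. If the distribution $\mathsf B(f)=\sum_i\zeta_i(\pi_i(f)\mathsf w_i)$ is nonzero, then its support is Zariski dense.
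\end{lem}

\begin{proof}
Let $Y$ be the Zariski closure of the support, taken over $\mathbb R$ if $w$ is complex. It is stable under $N$ on the right. Call $g$ \emph{good} if it lies in the support and is a smooth point of $Y$. The good points are Zariski dense in $Y$. Let $\xi\in\Lie\bar N$ define $\chi_N$. We show that $\Lie T_0$ and $\xi$ are tangent to $Y$ at the good points. Together with $\Lie N$ they generate $\g$, so this proves the lemma.

A conormal vector at a good point lies in $(\Lie N)^\perp=\Lie B$. It is also nilpotent. For finite $w$ this is because it lies in the wave front set of $\mathsf B$, which is nilpotent by \cite[Theorem A]{AGS}. For infinite $w$, a non-nilpotent conormal vector would give an element of the center of $U(\g)$ that raises the transversal order of every distribution supported on $Y$ (compare \cite{JSZ}). No nonzero polynomial in that element could kill $\mathsf B$. So the conormal vectors lie in $\Lie N$, and $Y$ is stable under $B$.

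Let $w$ be infinite. On distributions that are $\psi_N$-equivariant, a Casimir operator acts as an element of $U(\Lie T_0)$ plus a nonzero multiple of $\xi$. For complex $w$ we use both Casimir operators. The first summand is tangential. If $\xi$ were transversal, the Casimir operator would raise the transversal order by one, which is again impossible.

Let $w$ be finite, and suppose that $\xi$ is transversal at a good point $g_0$. Let $J_n$ be Rodier's subgroup, the conjugate of a congruence subgroup of level $n$ by $2\rho^\vee(\varpi)^{-n}$. It has a character defined by $\xi$ and trivial on $J_n\cap\bar B$. Let $e_n$ be the corresponding projector. For large $n$ it has rank one in each $\pi_i$ \cite{MoW,Va}. For a suitable constant $n_1$, the element $b=\exp(\varpi^{2n+n_1}\xi)$ normalizes $J_n$ and its character. By the Cayley--Hamilton theorem, $\mathsf B(\delta_g*e_n)$ is therefore a linear combination of the numbers $\mathsf B(\delta_{gb^i}*e_n)$, $1\le i\le k$.

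The group $J_n\cap\bar N$ has level at least $3n$, and $Y$ is stable under $B$. So $gb^iJ_n$ misses $Y$ when $g\in Y$ is near $g_0$ and $n$ is large. Thus $\mathsf B(\delta_g*e_n)=0$ for all $g$ near $g_0$ and all large $n$. The sets $g(J_n\cap\bar B)$ form a basis for the topology of $g_0\bar B$. By $N$-equivariance $\mathsf B$ vanishes near $g_0$, a contradiction.
\end{proof}

\section{The comparison and proof of Theorem \ref{main}}\label{s:proof}

In this section we assume Theorem \ref{FL}.

\subsection{The geometric identity}
For a test function on $G_D(\A)$ or $G(\A)$, let
\[
K_f(g_1,g_2)=\int_{[Z]}\sum_\gamma f(g_1^{-1}z\gamma g_2)\,dz .
\]
On $G_D$ we allow Schwartz functions at infinity. For $f$ on $G_D(\A)$, $f'$ on $G(\A)$ and $h=(h_1,h_2)\in[PD^\times]^2$, put
\begin{align*}
K^\sharp_f(h)&=\int_{[\bar U_D]}\int_{[U_D]}K_f(\bar uh_1,uh_2)\psi_{\bar U}(\bar u)\psi_U(u)^{-1}\,du\,d\bar u,\\
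\Pi_{f'}(g)&=\int_{[N]}K_{f'}(g,n)\psi_N(n)^{-1}\,dn .
\end{align*}
The Poincar\'e series $\Pi_{f'}$ has compact support on $[G/Z]$.

Let $S$ contain the archimedean places, the places of residue characteristic $\le p_0$, and those where $\psi$, $D$ or $\Phi$ is ramified. Let $\cH^S$ be the spherical Hecke algebra outside $S$. It is the same for $G$ and $G_D$.

\begin{prop}\label{geom}
For every $f'_S\in C_c^\infty((HP)(F_S))$ there is a test function $f_S$ on $G_D(F_S)$ such that, for all $T\in\cH^S$ and all $h$,
\[
\int_{[\Sp_6]}(\Pi_{f'_S\otimes T})^{\bar V}(gt_h)\,\theta(g,h;\Phi)\,dg=K^\sharp_{f_S\otimes T}(h).
\]
\end{prop}

\begin{proof}
Write $f'=f'_S\otimes T$ and
\[
\Psi(g)=\int_{H(\A)}f'(t_h^{-1}h'^{-1}g)\,\psi_H(h')\,\omega(h')\Phi_h\,dh' .
\]
Unfolding, the left side is
\[
\int_{[Z]}\int_{[N]}\sum_{\gamma\in H(F)\bsl G(F)}\sum_{x\in D^3}\Psi(z\gamma n)(x)\,\psi_N(n)^{-1}\,dn\,dz .
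\]
By the support condition only $\gamma=s(a)u$ contributes, with $a\in A(F)$ and $u\in U(F)$. The sum over $u$ unfolds to $U(\A)$. The integral over $[N\cap M]$ imposes $\Nm x_j=d_j(a)$. Since $\omega(g)\Phi_h=(\omega(t_h^{-1}gt_h)\Phi)_h$, we obtain
\[
\int_{[Z]}\sum_{m\in M_D(F)}\Theta_{f',\Phi}(h_1^{-1}zmh_2)\,dz .
\]
If $f_S$ is supported in $\bar U_DM_DU_D$, the right side unfolds to the same expression with $O_{f_S\otimes T}$ in place of $\Theta_{f',\Phi}$. The function $\Theta_{f'_S,\Phi_S}$ has compact support in $a$ and is a Schwartz function of $x$. So it equals $O_{f_S}$ for a product function $f_S$ on $\bar U_D\times M_D\times U_D$. Outside $S$ we apply Theorem \ref{FL}.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
By Proposition \ref{RS} and \S\ref{ss:SW}(1), there are $D$ and $\Phi$ such that
\[
\cZ_\Phi(\varphi)=\int_{[C/Z]}\varphi^{\bar V}E_\Phi
\]
is nonzero at some $\varphi\in\pi$. Take $S$ as above, containing all places of small residue characteristic, and so large that $\varphi$ is unramified outside $S$. Choose $v\notin S$ with $\pi_v$ tempered.

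Let $\cA$ and $\cA_D$ be the eigenspaces of $\cH^S$, with the eigenvalues of $\pi$, in $L^2([G/Z])$ and $L^2([G_D/Z])$. Write $\pr$ for the orthogonal projections onto them. Both spaces are cuspidal. Indeed, $\cH(G_v)$ has no eigenvector in the continuous spectrum, and a discrete representation with a tempered component is cuspidal \cite[Proposition 4.10]{Cl}.

By Lemma \ref{finite}, $\cA$ has finite length under $G(F_S)$. Consider the distribution
\[
\mathsf B(f'_S)=\cZ_\Phi(\pr\Pi_{f'_S\otimes1}).
\]
The orthogonal complement in $\cA$ of the forms with $\varphi^N=0$ is a finite sum of inequivalent generic representations. By Proposition \ref{RS}, $\cZ_\Phi$ is nonzero on this complement. So $\mathsf B$ is nonzero, and in each variable it has the form considered in Lemma \ref{support}. We apply that lemma at one place after another. This gives $f'_S$ supported in $(HP)(F_S)$ with
\begin{equation}\label{nonzero}
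\cZ_\Phi(\pr\Pi)\ne0,\qquad\Pi=\Pi_{f'_S\otimes1}.
\end{equation}

Take $f_S$ as in Proposition \ref{geom}. Apply $\alpha$ in the variable $h$ and integrate. By \S\ref{ss:SW}(2), there is $c\neq0$ such that
\[
c\,\cZ_\Phi(T\Pi)=\int_{[PD^\times]^2}\alpha K^\sharp_{f_S\otimes T}(h)\,dh\qquad(T\in\cH^S),
\]
and the integral converges absolutely. Let $y,z$ be given by Proposition \ref{growth} for $\bar V$. If $D$ is split, let $y_0,z_0$ be the elements for $U$, which are also those for $\bar U$. Otherwise put $y_0=z_0=1$. The coefficients of $y_0$ are real and invariant under $g\mapsto g^{-1}$, since $-1$ lies in the Weyl group of $\mathrm E_7$. Hecke operators in the variable $h$ commute with $\alpha$, and act on the integral through the trivial representation. Hence
\begin{equation}\label{spec}
c\,\cZ_\Phi(zz_0^2T\Pi)=\alpha(1)\int_{[PD^\times]^2}(y_0\otimes y_0)K^\sharp_{f_S\otimes zT}(h)\,dh .
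\end{equation}

By Proposition \ref{growth}, $\cZ_\Phi\circ z$ extends continuously to the smooth vectors of $L^2([G/Z])$. Likewise
\[
\ell_1(\varphi)=\int_{[PD^\times]}(y_0\varphi)^{\bar U},\qquad\ell_2(\varphi)=\int_{[PD^\times]}(y_0\varphi)^U
\]
are continuous on the smooth vectors of $L^2([G_D/Z])$. For nonsplit $D$ this holds because the domains are compact. By Dixmier--Malliavin, $f'_S$ and $f_S$ are finite sums of convolutions $f_1*f_2^*$. So each side of \eqref{spec} is a finite sum of matrix coefficients of $T$ on an $L^2$-space. On the right they are multiples of $\langle zT\phi_2,\phi_1\rangle$, where $\phi_i$ represents the bounded functional $\ell_i\circ f_i$.

By the spectral theorem, each side is the integral of $T$ against a finite complex measure on a compact space of hermitian characters of $\cH^S$. The two measures agree, by the Stone--Weierstrass theorem. Compare their masses at the character of $\pi$. On the left the mass is
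\[
c\,z(\pi_v)z_0(\pi_v)^2\,\cZ_\Phi(\pr\Pi),
\]
which is nonzero by \eqref{nonzero} and Proposition \ref{growth}(2). So $\pr\phi_2\ne0$ for one of the terms on the right. This means that $\ell_2$ is nonzero on $\cA_D$, where it equals $z_0(\pi_v)\cP_D$. By continuity $\cP_D$ is nonzero on an irreducible cuspidal representation $\pi_D$ that meets $\cA_D$. This proves Theorem \ref{main}, granted Theorem \ref{FL}.\qed

\section{The proof of Theorem \ref{FL}}\label{s:FL}

From now on $F$ is a local field with ring of integers $\cO$, uniformizer $t$ and residue field $k$ of order $q$. We take $p$ so large that the statements about fixed varieties over $\mathbb Q$ made here and in section \ref{s:groups} remain true modulo $p$. Put $K=G(\cO)$, $K_M=M(\cO)$ and $\Theta_T=\Theta_{T,\Phi_0}$.

For a dominant coweight $\la$, let $T_\la$ be the function whose Satake transform is $\operatorname{ch}_\la$. It suffices to treat $T=T_\la$. By the Kato--Lusztig formula,
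\begin{equation}\label{KL}
q^{-\langle\rho,\la\rangle}1_{Kt^\la K}=T_\la+\sum_{\la'<\la}O(q^{-1})\,T_{\la'} .
\end{equation}
On the supports of $O_T$ and $\Theta_T$ we have $\val\nu=\langle\nu,\la\rangle$, and we consider only such $m\in M$. Put $\deg m=(\val\varpi_i(m))_{i\in I}$.

\subsection{The simplest orbits}

\begin{lem}\label{levi}
For $T\in\cH(M)$ and $(x,a)\in M$,
\[
|d_1d_2d_3(a)|\int_{M^{\rm der}}T(h\,s(a))\,\omega(h^{-1})\Phi_0(x)\,dh=T(x,a).
\]
\end{lem}

\begin{proof}
This is Eichler's commutation relation. It suffices to treat one factor $\GL_2$, with $T$ supported on elements of determinant in $d\cO^\times$. Let $\mathbf 1$ be the characteristic function of $M_2(\cO)$, and put $y'=(v,dy)$. In the linear model the integral at $(v,y)$ is $\int T(\gamma)\mathbf1(y'\gamma^{-1})\,d\gamma$. Since the Hecke algebra is commutative, this equals $\int T(\gamma)\mathbf1(\gamma^{-1}y')\,d\gamma$. Its Fourier transform in $y$ is $|d|^{-1}\int T(\gamma)\mathbf1(\gamma^{-1}x)\,d\gamma$. For $\det x=d$ this is $|d|^{-1}T(x)$.
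\end{proof}

\begin{lem}\label{zero}
Let $T=T_\la$ and $\mu=w_0\la$. Both $O_T$ and $\Theta_T$ vanish unless $\deg m\ge\deg t^\mu$. On the set $\deg m=\deg t^\mu$ both equal $\delta_P^{1/2}T$. The integral of $\delta_P|T|^2$ over this set is at least $1$.
\end{lem}

\begin{proof}
Let $g=k_1t^{\mu'}k_2$ lie in the support of $T$, with $\mu'$ antidominant. The function $\Delta_i(g)$ is an integral linear form in $gv_i$, where $v_i$ is a highest weight vector. So $\val\Delta_i(g)\ge\langle\varpi_i,\mu'\rangle\ge\langle\varpi_i,\mu\rangle$.

Suppose that equality holds for all $i\in I$. Let $P'\supset\bar B$ be the parabolic subgroup defined by $\mu'$. Modulo $t$, the point $k_2P$ then lies in the open $P'$-orbit of $G/P$. Hence $k_2\in P'(\cO)P(\cO)$. So $g=kmu$ with $k\in K$, $m\in t^{\mu'}K_M$ and $u\in U(\cO)$. The $\Delta_i(k)$ are units, so $k\in H_1(\cO)P(\cO)$ in the notation of \S\ref{ss:open}. As $m^{-1}U(\cO)m\subset U(\cO)$, we get $g\in H_1(\cO)MU(\cO)$.

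Both orbital integrals therefore reduce to $M$, and Lemma \ref{levi} applies. The last assertion comes from the double coset $K_Mt^\mu K_M$.
\end{proof}

\begin{lem}\label{one}
Let $T=1_K$ and $i\in I$. On the set $\deg m=\deg\alpha_i^\vee(t)$ we have $O_T=\Theta_T$. The integral of $|O_T|^2$ over this set is $q^{-1}+O(q^{-2})$.
\end{lem}

\begin{proof}
Let $P_i=L_iU_i$ be obtained by adding $\alpha_i$ to $M$. Then $H\cap P_i$ is contained in $L_i$. It is $M^{\rm der}$ times the root group of $-\alpha_i$ if $i=1,3$, and $\Sp_4\times\SL_2$ if $i=4,6$. We claim that
\[
H_1P_i=\{\Delta_j\ne0\text{ for }j\in I,\ j\ne i\}.
\]
For $H_1=\bar U$ this is standard. For $H$, the local structure theorem writes the quotient of the right side by $H$ as $Y\times U_i$, with $Y$ an $L_i$-variety. The divisor $\Delta_i=0$ is not $P_i$-stable, so the open orbit of $Y$ has complement of codimension at least $2$. For $i=4,6$ the open orbit is affine, so the complement is empty. For $i=1,3$ we have $\dim Y=6$, the group $M^{\rm der}$ acts trivially, and the center of $L_i$ has orbits of dimension $4$. A point of the complement would be fixed by $\SL_2^4$, whereas $H$ has rank $3$. This proves the claim. Consequently both orbital integrals can be computed in $L_i$.

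Let $i=1,3$. The root groups of $\pm\alpha_i$ commute with $M^{\rm der}$, and the characters on them are the same on both sides. Lemma \ref{levi} gives the identity. The common value is $q^{-1}$ times a Kloosterman sum, on a set of volume $1$.

Let $i=4$; the case $i=6$ is the same. The third block is covered by Lemma \ref{levi}, so we work in $\GL_4$. We may take $t=d_1$. Then $\epsilon=d_1d_2$ is a unit and $\delta_P^{1/2}=q^{-2}$. Put $\psi_0(b)=\psi(b/t)$, $X_1=tx_1^{-1}$ and $X_2=tx_2$. We show that both sides vanish unless $x_1$ and $X_2$ are integral, and that then both equal
\begin{equation}\label{rank1}
q^{-2}\Big(\sum_{b\in k^\times}\psi_0\big(b-\tr(X_1X_2)/b\big)+q\cdot\mathbf1[X_2\in k^\times x_1\bmod t]\Big).
\end{equation}

For $O_T$ we integrate $\psi(-\tr X-\tr Y)$ over the pairs $(X,Y)$ for which
\[
\begin{pmatrix}x_1&x_1Y\\Xx_1&Xx_1Y+x_2\end{pmatrix}
\]
is integral. This forces $x_1$ and $X_2$ to be integral. Modulo $t$ write $X_1=aa^*$ and $X_2=cc^*$, with columns $a,c$ and rows $a^*,c^*$. The solutions modulo $M_2(\cO)$ are $tX=b\,ca^*$ and $tY=-b^{-1}ac^*$, with $b\in k^\times$. We have $(a^*c)(c^*a)=\tr(X_1X_2)$, and both factors vanish exactly when $X_2\in k^\times x_1$. This gives \eqref{rank1}.

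For $\Theta_T$ we use the linear model. There the integral over $\Sp_4$, at $g$ and $y\in M_{2\times4}$, is $1$ if ${}^tgJg$ is unimodular and $yg$ is integral, and $0$ otherwise. Take
\[
g=s(a)\begin{pmatrix}1&Y/t\\&1\end{pmatrix},\qquad Y=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}.
\]
The first condition says that $Y$ is integral and $\det Y\equiv-\epsilon$. Write $x_1=(v,z)$ and $X_2=(v',z')$ in columns, and let $\langle\cdot,\cdot\rangle$ be the determinant. The Fourier transform forces these four columns to be integral, and gives
\[
\Theta_T=q^{-4}\sum_{\substack{Y\in M_2(k)\\\det Y=-\epsilon}}\ \sum_{\substack{w\in k^2\\v'+\alpha v+\gamma w=0}}\psi_0\big(\langle z,w\rangle-\epsilon^{-1}\langle z',\beta v+\delta w\rangle-\gamma\big).
\]
Modulo $t$ we have $\langle v,z\rangle=\langle v',z'\rangle=0$ and $\langle v',z\rangle+\langle v,z'\rangle=\tr(X_1X_2)$. If $\gamma\ne0$, solve for $w$ and $\beta$. The phase becomes $\tr(X_1X_2)/\gamma-\gamma$, and $\alpha,\delta$ are free. This is the first term of \eqref{rank1}. If $\gamma=0$, the sum over $w$ vanishes unless $X_2=-\alpha x_1$. In that case the phase is zero, and $w,\beta$ are free. This is the second term.

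Finally, the support has volume $(q+1)^2$. The second term of \eqref{rank1} occurs on a proportion $O(q^{-2})$ of it, and $\tr(X_1X_2)=0$ on a proportion $O(q^{-1})$. In both cases the center of $K_M$ moves the argument of the Kloosterman sum uniformly over $k^\times$. The mean square of that sum is $q+O(1)$, which gives the norm.
\end{proof}

\subsection{A mean square estimate}
In this subsection the constants are independent of $F$ and $\psi$.

\begin{lem}\label{cancel}
Let $R$ be $N,U,\bar U$ or $\bar V$. Let $R'$ be $R(F)$ or $R_n=\h(t)^{-n}R(\cO)\h(t)^n$. For dominant $\mu\ne0$,
\[
\int_{R'\cap Kt^\mu K}\psi_R(r)\,dr=O_\mu(q^{\langle\rho,\mu\rangle-1}).
\]
\end{lem}

\begin{proof}
By symmetry we may assume that $R\subset N$. By \eqref{KL}, the domain has volume $O(q^{\langle\rho,\mu\rangle})$. The integral does not change when $\chi_R$ is conjugated by an integral point of the Levi factor. The orbit of $\chi_R$ is open, with connected stabilizer, so these conjugates fill a proportion $1-O(q^{-1})$ of all integral homomorphisms $R\to\mathbb G_a$. Up to the stated error, the integral thus equals its average over all such homomorphisms. That average is the volume of the set of $r\in R'\cap Kt^\mu K$ with integral image in the abelianization of $R$. This volume is at most the corresponding one for $R'=N(F)$. By the same argument the latter is $\int_{N\cap Kt^\mu K}\psi_N$, up to the stated error. Now use \eqref{KL} and the Casselman--Shalika formula, which gives $\int_NT_\mu\psi_N=0$ for $\mu\ne0$.
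\end{proof}

\begin{prop}\label{L2}
Fix $\la$ and a bound on $\deg m$, and let $\|\cdot\|$ be the $L^2$-norm on the corresponding part of $M$. For $T=T_\la$, the norms of $O_T$ and $\Theta_T$ are bounded, and $\|O_T-\Theta_T\|^2=O(q^{-1})$. For $T=1_K$,
\[
\|O_T-\Theta_T\|^2=O(q^{-3/2}),\qquad\|O_T-1_{K_M}\|^2=O(q^{-1}).
\]
\end{prop}

\begin{proof}
For $O_T$, consider the unitary representation of $G$ induced from $(\bar U,\psi_{\bar U})$, and put $R=U$. For $\Theta_T$, consider the one induced from $(H,\omega\otimes\psi_H)$, and put $R=N$. Let $e_\la$ be the $K$-fixed vector obtained by averaging $T_\la$, or $T_\la\otimes\Phi_0$, over $H_1$.

We first show that
\begin{equation}\label{coef}
\langle1_{Kt^\mu K}e_0,e_0\rangle=O(q^{\langle\rho,\mu\rangle-1})\qquad(\mu\ne0).
\end{equation}
In the first case this is Lemma \ref{cancel}. In the second we must integrate $\psi_H(h)\langle\omega(h)\Phi_0,\Phi_0\rangle$ over $H\cap Kt^\mu K$. The part over $\Sp_6(\cO)$ is again covered by Lemma \ref{cancel}. Consider the part over the double coset of a dominant $(b_1,b_2,b_3)\neq0$ in $\Sp_6$. The double coset has volume $O(q^{6b_1+4b_2+2b_3})$, and the matrix coefficient is $q^{-2(b_1+b_2+b_3)}$. By the Satake transform from $G$ to $L$, the fibers in $\bar V$ have volume $O(q^{\langle\rho,\mu\rangle-5b_1-3b_2-b_3})$. The product is $O(q^{\langle\rho,\mu\rangle-b_1-b_2-b_3})$, which proves \eqref{coef}.

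By \eqref{KL} and \eqref{coef}, $\|e_\la\|^2=1+O(q^{-1})$, and $q^{-\langle\rho,\mu\rangle}\langle1_{Kt^\mu K}e_\la,e_\la\rangle$ is bounded. Now consider
\[
\frac1{\vol R_n}\Big\|\int_{R_n}\psi_R(r)^{-1}re_\la\,dr\Big\|^2=\int_{R_n}\langle re_\la,e_\la\rangle\,\psi_R(r)^{-1}\,dr .
\]
The group $R_n$ meets a set of double cosets of $K$ that is bounded independently of $q$. By Lemma \ref{cancel} the right side is $1+O(q^{-1})$. For $\la=0$ it is $1+O(q^{-2})$.

On the left, keep only the points $mu$, or $s(a)u$, with degree within our bound and with $u\in U\cap R_n$. The coordinates of the $U$-component on $H_1P$ are regular functions divided by powers of the $\Delta_i$. So if $n$ is large in terms of $\la$ and the bound, the integral over $U\cap R_n$ is the integral over $U$. In the second case, the integral over $R_n\cap M$ restricts $x$ to $\det x_j\in d_j(a)(1+t^{2n}\cO)$. We find that the left side is at least $c\|O_T\|^2$, or $c(1-q^{-2})^3\|\Theta_T\|^2$. Here
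\[
c=\frac{\#(H_1P)(k)}{\#G(k)}=1-\frac4q+O(q^{-3/2})
\]
by the Lang--Weil estimate, since the complement of $H_1P$ consists of four geometrically irreducible divisors.

So both squared norms are at most $1+O(q^{-1})$. By Lemma \ref{zero}, the two functions agree on a set that carries mass at least $1$. For $\la=0$ the squared norms are at most $1+4q^{-1}+O(q^{-3/2})$. By Lemmas \ref{zero} and \ref{one}, the functions agree on a set that carries mass $1+4q^{-1}+O(q^{-2})$. The assertions follow.
\end{proof}

\subsection{Coordinates}
We treat the two sides together, by means of the data
\[
\text{(a)}\quad(S_1,R_1,E,R_2)=(1,\bar U,0,U),\qquad\qquad\text{(b)}\quad(S_1,R_1,E,R_2)=(\Sp_6,\bar V,M_{2\times6},N).
\]
The group $(S_1\ltimes R_1)\times R_2$ acts on $E\times G$ by $(y,g)\mapsto(ys^{-1},r_1sgr_2)$. We define a slice $\Sigma\subset E\times G$.
\begin{itemize}
\item[(a)] $\Sigma$ consists of the $(x,a)\in M$ with $x_j=\left(\begin{smallmatrix}v_{j1}&z_{j1}\\v_{j2}&*\end{smallmatrix}\right)$ and $v_{j1}\ne0$.
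\item[(b)] $\Sigma$ consists of the $(y,s(a))$ for which $y$ has blocks $\left(\begin{smallmatrix}v_{j1}&0\\v_{j2}&\eta_j\end{smallmatrix}\right)$ with $v_{j1}\ne0$.
\end{itemize}
In both cases $\Sigma\simeq\Gm^8\times\mathbb A^6$, and the action identifies $S_1R_1\times\Sigma\times R_2$ with an open subset of $E\times G$. As coordinates $\Delta_1,\dots,\Delta_8$ on $\Gm^8$ we take the $\Delta_i$ for $i\in I$, the character $\nu$, and the three functions $v_{j1}\prod_{i\in I}\Delta_i^n$. Here $n$ is so large that all eight extend to invariant regular functions on $E\times G$. The open subset is then $\{\Delta\ne0\}$, where $\Delta=\Delta_1\cdots\Delta_8$.

Let $\mathsf j(\sigma)$ be the Jacobian of the action, with respect to the invariant measure $d\sigma$ on $\Gm^8\times\mathbb A^6$. Then
\[
|\mathsf j|=\delta_P\prod_j|d_j|^{-1}\ \text{ in case (a)},\qquad|\mathsf j|=\delta_P\prod_j|v_{j1}|^2|d_j|^{-1}\ \text{ in case (b)}.
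\]
For $\sigma=(y,g)\in\Sigma$ put
\[
I_T(\sigma)=|\mathsf j(\sigma)|^{1/2}\int1_{E(\cO)}(ys^{-1})\,T(r_1sgr_2)\,\psi_{R_1}(r_1)^{-1}\psi_{R_2}(r_2)^{-1}\,ds\,dr_1\,dr_2 .
\]
In the Fourier transform of \S\ref{ss:orb}, substitute $y_j={}^t(0,\eta_j)+b_jv_j$. The integral over the $b_j$ is the integral over $N\cap M$. We get
\begin{equation}\label{FT}
|d_1d_2d_3|^{-1/2}O_T=I_T^{(a)},\qquad|d_1d_2d_3|^{-1/2}\Theta_T=\widehat{I_T^{(b)}},
\end{equation}
where the hat is the Fourier transform from $(\eta_j)$ to $(z_{j1})$. The measure $|d_1d_2d_3|^{-1}d\sigma$ is a Haar measure on $M$.

\subsection{The complexes}
Let $X\subset\mathbb A^1_k=\operatorname{Spec}k[t]$ be an open neighborhood of $0$, with a nowhere vanishing differential $\kappa$. Let $\psi_0$ be a nontrivial character of $k$. On the completion at a point of $X$ we use the character $b\mapsto\psi_0(\operatorname{Tr}\Res b\kappa)$. We put $T=T_\la$ at $0$ and $T=1_K$ at the other points.

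Fix $c$ so large that each $t^c\Delta_i$ is regular on integral $y$ and on $g$ of type $\le\la$. Fix eight degrees and a large integer $n$. For monic polynomials $D_1,\dots,D_8$ of these degrees with zeros in $X$, put $\mathsf D=tD_1\cdots D_8$. Let $\hat\cO$ be the $\mathsf D$-adic completion of the polynomial ring. Let $\cB$ be the scheme that classifies the $D_i$ together with $\sigma\in\Sigma(\hat\cO[1/\mathsf D])$, in the following sense. The coordinate $\Delta_i$ lies in $t^{-c}D_i\hat\cO^\times$ and is taken modulo $1+\mathsf D^n\hat\cO$. The six additive coordinates lie in $\mathsf D^{-n}\hat\cO/\mathsf D^n\hat\cO$. This scheme is of finite type over $k$. A point of $\cB$ over a finite field represents a ball in $\prod_x\Sigma(F_x)$, where $x$ runs over the zeros of $\mathsf D$.

\begin{prop}\label{dual}
In each of the cases (a) and (b) there is a mixed $\ell$-adic complex $\mathcal K_{\psi_0}$ on $\cB$ whose Verdier dual is $\mathcal K_{\psi_0^{-1}}$. Its trace function over every finite extension of $k$ is $\pm\vol(\text{ball})^{1/2}\prod_xI_T(\sigma)$, with a fixed sign.
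\end{prop}

\begin{proof}
\emph{Construction.} Let $W_1$ and $W_2$ be the affine closures of $R_1\bsl G$ and $G/R_2$. The boundary of $G/R_2$ is the zero set of $g\mapsto gv$, for any highest weight vector $v$ whose line is stabilized exactly by the normalizer of $R_2$. The same holds for $R_1\bsl G$. The reductive group $\Gamma=S_1\times G\times G$ acts on the affine variety
\[
\cW=E\times W_1\times G\times W_2 .
\]
The invariant function $\Delta(y,w_1gw_2)$ extends to $\cW$ and vanishes on both boundaries. Hence $\cW[1/\Delta]\simeq\Gamma\times\Sigma$.

Let $\bar Y$ classify a point of $\cB$ together with a point $\gamma$ of the affine Grassmannian of $\Gamma$ along $\mathsf D$, subject to the following condition. In $\gamma^{-1}\sigma=(y,w_1,g,w_2)$, the entries $y,w_1,w_2$ are defined over $\hat\cO$, and $g\in G(\hat\cO[1/t])$ has type $\le\la$ at $0$. The coordinates of $\gamma$ and $\sigma$ are polynomials in these entries and $1/\Delta$. So the condition bounds their poles by a power of $\mathsf D$ that does not depend on $n$. For large $n$ the condition therefore depends only on the point of $\cB$, and $f:\bar Y\to\cB$ is proper.

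Let $\iota:Y\to\bar Y$ be the open subset where $w_1,w_2$ avoid the boundaries. On $Y$, lift $w_1,w_2$ to $g_1,g_2\in G(\hat\cO)$. Let $r_1,r_2$ be the components of $(y,g_1gg_2)$ in $R_1$ and $R_2$, and put
\[
\mathsf p=-\Res\big(\chi_{R_1}(r_1)+\chi_{R_2}(r_2)\big)\kappa ,
\]
the residue being summed along $\mathsf D$. For large $n$ this is a well-defined regular function on $Y$.

We shall use one remark twice. Let $\mathsf A$ be a $\bar k$-algebra, complete with respect to an ideal modulo which we are given a constant point of $\bar Y$. Then any lift of $(y,w_1,g,w_2)$ to $\prod_x\mathsf A[[t-x]]$, with $g$ of type $\le\la$ at $0$, defines an $\mathsf A$-point of $\bar Y$. Indeed, Weierstrass preparation applied to $t^c\Delta_i$ recovers $D_i$, and then $\gamma$ and $\sigma$ are determined.

The varieties $E$, $R_1\bsl G$ and $G/R_2$ are smooth. By the remark and the infinitesimal criterion, $g$ defines a smooth map from $Y$ to the stack of modifications of type $\le\la$. Let $\cL$ be the pullback of the intersection complex, normalized to be perverse of weight $0$, tensored with the Artin--Schreier sheaf of $\mathsf p$. Its dual is the same sheaf for $\psi_0^{-1}$.

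Over the open stratum, the tangent space of $Y$ is a quotient of two lattices. The larger consists of the deformations of $(y,w_1,g,w_2)$. The smaller is spanned by $\Lie\Gamma(\hat\cO)$ and the deformations of $\sigma$ within its ball. Computing the index gives
\[
q^{-\dim Y}=\vol(\text{ball})\,q^{-2\langle\rho,\la\rangle}\prod_x|\mathsf j|_x .
\]
Up to sign, $T_\la$ is the trace function of the intersection complex. So $\mathcal K_{\psi_0}=f_*\iota_!\cL$ has the required trace function. It remains to prove that $\iota_!\cL=\iota_*\cL$. The argument adapts the one for Whittaker sheaves in \cite{FGV}.

\emph{A stabilizer at the boundary.} Let $b$ be a geometric point of $\bar Y\smallsetminus Y$. Suppose that $w_2$ meets the boundary at $x$; the case of $w_1$ is symmetric. Write $w_2=k_0lR_2$, with $k_0\in G(\cO_x)$ and $l$ in the Levi factor. Then $\nu(l)$ is a unit. For the simple roots $\alpha_i$ in $R_2$, the $\varpi_i(l)$ are integral and are not all units. So $\det(\Ad l|\Lie R_2)$ has positive valuation.

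Let $\g_{(i)}$ be the $\h$-weight spaces, and consider the polynomial $\prod_{i>0}\det(\ad(\cdot)^i:\g_{(i)}\to\g_{(-i)})$ on $\g_{(-2)}$. It is a unit at $\xi$. At $\Ad(l)\xi$ it is a unit times $\det(\Ad l|\Lie R_2)^{-2}$. So $\Ad(l)\xi$ is not integral. Hence there is a one-parameter subgroup $\tau\mapsto r_\tau$ of $R_2(\cO_x)$ with
\[
-\Res\chi_{R_2}(l^{-1}r_\tau l)\,\kappa=\tau .
\]
The elements $\gamma_\tau=k_0r_\tau k_0^{-1}\in G(\cO_x)$ fix $w_2$.

\emph{Vanishing of the stalk.} Let $(\mathsf A_0,\mathfrak m)$ be the complete local ring of $\bar Y$ at $b$. Let $\mathsf A$ be the $\mathfrak m$-adic completion of $\mathsf A_0[\tau]$. The natural map $a_0:\operatorname{Spec}\mathsf A\to\bar Y$ is regular. Choose a representative $(y,w_1,g,w_2)$ over $\mathsf A_0$, and replace $w_2$ by $\gamma_\tau w_2$ at $x$. Nothing changes modulo $\mathfrak m$, so the remark gives a second map $a_1:\operatorname{Spec}\mathsf A\to\bar Y$. The two maps agree on $\tau=0$, and both send the line $\operatorname{Spec}\mathsf A/\mathfrak m\mathsf A$ to $b$. They have the same inverse image of $Y$, and the same $g$.

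Consider the difference between the values of $\chi_{R_1}(r_1)+\chi_{R_2}(r_2)$ at $(y,g_1g\gamma_\tau g_2)$ and at $(y,g_1gg_2)$. It does not depend on the lifts $g_1,g_2$. So it is a regular function of $(y,w_1,g,w_2)$ and $\gamma_\tau$ wherever both values of $\Delta$ are invertible. Taking its residue, we see that $a_1^*\mathsf p-a_0^*\mathsf p$ extends to an element $\phi\in\mathsf A$, and that $\phi\equiv\tau$ modulo $\mathfrak m$. Base change gives a map
\[
a_1^*\iota_*\cL\longrightarrow\iota_*a_1^*\cL=(\iota_*a_0^*\cL)\otimes\cL_{\psi_0}(\phi)=(a_0^*\iota_*\cL)\otimes\cL_{\psi_0}(\phi),
\]
where the last equality holds because $a_0$ is regular. Restrict this map to the line and take cohomology sheaves. We get a map from a constant sheaf to a constant sheaf twisted by $\cL_{\psi_0}(\tau)$. Such a map is zero. But at $\tau=0$ it is the identity of the stalk of $\iota_*\cL$ at $b$. So that stalk vanishes.
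\end{proof}

\subsection{The end of the proof}
The Fourier--Deligne transform in the variables $\eta_j\in\mathsf D^{-n}\hat\cO/\mathsf D^n\hat\cO$, normalized to be unitary, commutes with duality up to inverting $\psi_0$. By \eqref{FT} and Proposition \ref{dual}, there is therefore a class $\mathcal E_{\psi_0}$ in the Grothendieck group of mixed sheaves on $\cB$, with dual $\mathcal E_{\psi_0^{-1}}$, whose trace function is
\[
\vol(\text{ball})^{1/2}\prod_x|d_1d_2d_3|_x^{-1/2}\cdot\Big(\prod_xO_T-\prod_x\Theta_T\Big).
\]

Let $k_r$ be the extension of $k$ of degree $r$. We estimate the sum of the squared absolute values of this function over $\cB(k_r)$. Fix the $D_i$. At a zero $x\ne0$ of $\mathsf D$, some $\Delta_i$ is not a unit. The part of $K_M$ where this happens has volume $O(q_x^{-1})$. By Proposition \ref{L2}, both local factors at $x$ have squared norm $O(q_x^{-1})$ on the relevant set, and their difference has squared norm $O(q_x^{-3/2})$. At $0$ the corresponding bounds are $O(1)$ and $O(q^{-r})$. So these $D_i$ contribute
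\[
O\Big(q^{-r/2}\prod_{x\ne0}q_x^{-1}\Big).
\]
The number of tuples $(D_i)$ with $\sum_{x\neq0}\deg x=e$ is $O(q^{re})$. Hence the whole sum is $O(q^{-r/2})$. The same holds for $\psi_0^{-1}$.

Suppose that $\mathcal E_{\psi_0}\ne0$. Duality negates weights. So, after inverting $\psi_0$ if necessary, the largest weight $w$ of a simple perverse sheaf occurring in $\mathcal E_{\psi_0}$ is $\ge0$. For two simple perverse sheaves of weight $0$, the inner product of their trace functions over $k_r$ is the trace of the $r$-th power of Frobenius on the dual of their geometric $\operatorname{Hom}$ space, up to $O(q^{-r/2})$ \cite[\S\S1.7--1.8]{Ka}. Its Ces\`aro mean in $r$ is zero if the sheaves are not isomorphic, and positive if they are. So $q^{-rw}$ times our sum has positive Ces\`aro mean. This contradicts the estimate. Thus $\mathcal E_{\psi_0}=0$.

Take all $D_i$ to be powers of $t$, and let the degrees and $n$ vary. We obtain $O_T=\Theta_T$ over $k((t))$ on the dense set $\Sigma$, and hence on $M$. Every unramified character of $k((t))$ agrees on a given compact set with one defined by some $\kappa$. This proves Theorem \ref{FL} in characteristic $p$, with a bound $p_0$ independent of $\la$.

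Finally take $T=1_{Kt^\la K}$. Remove the common factor $\delta_P^{1/2}$, and write $\Theta_T$ in the linear model. Both sides are then absolutely convergent integrals of motivic exponential functions, with $m$, $\la$ and a uniformizer as parameters. Their difference is a motivic exponential function of these parameters \cite{CGH}. By the transfer principle of Cluckers and Loeser \cite[\S9.2]{CL}, for large $p$ the vanishing of such a function, for all parameters and all additive characters, depends only on the residue field. After increasing $p_0$, we obtain Theorem \ref{FL} in characteristic zero. With it, Theorem \ref{main} is proved.\qed

\end{document}
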